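\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\title{Are the ground states in a constant magnetic field\\ symmetric in every dimension?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}[c]{0.8\textwidth}\small
Abstract: {\sf We consider Schr\"odinger equations with a focusing cubic interaction, local or nonlocal, in a constant magnetic field. For the Choquard equation, we prove that, in every dimension and for every field, all the ground states are positive and symmetric, up to a magnetic translation and a constant phase.

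For fields of full rank, we obtain the same conclusion for the cubic Schr\"odinger equation in $\R^4$, and for its subcritical fractional and higher order versions in every even dimension.

The field may act with different strengths on several planes, and no magnetic rearrangement is used. Instead, we compute the least energy through Gaussian integrals on large random graphs. The magnetic phase is felt only along cycles, and these graphs have too few short cycles for it to matter.}
\end{minipage}
\end{center}
\bigskip

MSC Classification Numbers: 35Q55, 35B06, 35J61, 05C80.
\bigskip

\begin{flushright}
{\footnotesize
{\it ``C'est la dissym\'etrie qui cr\'ee le ph\'enom\`ene.''}

Pierre Curie, 1894}
\end{flushright}
\bigskip

\section{Introduction}

This paper investigates whether the ground states of a nonlinear Schr\"odinger equation inherit the symmetries of a constant magnetic field, when the field is not small and acts on more than one plane.

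Without a magnetic field, one settles such questions by replacing a function with its modulus and then rearranging it. In a magnetic field this procedure breaks down at the first step, since a nonconstant phase can lower the energy. A ground state might therefore prefer an elongated shape, or carry vortices. For attractive interactions one expects that this does not happen, and that all the angular momentum is carried by the center of mass (compare with \cite{WGS}).
\medskip

Let us describe the setting. Up to an isometry and a change of gauge, a nonzero constant field in $\R^n$ has the following form. We write $\R^n=\C^m\times\R^k$ and $x=(z_1,\dots,z_m,y)$, with $m\ge1$ and $k\ge0$, and we take the vector potential
\[
A(x):=(i\omega_1z_1,\dots,i\omega_mz_m,0),\qquad \omega_1,\dots,\omega_m>0 .
\]
The number $2m$ is the rank of the field. If $L_j:=-i\partial_{\theta_j}$ is the angular momentum in the $j$-th plane, the magnetic Laplacian is
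\[
H_A:=(-i\nabla-A)^2=-\Delta+|A|^2-2\sum_{j}\omega_jL_j ,
\]
and the bottom of its spectrum is $\lambda_0:=2\sum_j\omega_j$. It commutes with the magnetic translations $\tau_\xi u(x):=e^{iA(\xi)\cdot x}u(x-\xi)$.

Given $\mu>-\lambda_0$, we study the Choquard equation
\begin{equation}\label{CH}
H_Au+\mu u=\big(|x|^{-\gamma}*|u|^2\big)u\quad\text{in }\R^n
\end{equation}
and the cubic equation
\begin{equation}\label{CU}
(H_A+\mu)^su=|u|^2u\quad\text{in }\R^n .
\end{equation}
A ground state is a nontrivial finite energy solution of least action (see Subsection~\ref{sec:var}). We say that a function is $A$-symmetric if it is positive and, for each eigenspace $E$ of the quadratic form $|A(x)|^2$, it is radially nonincreasing in the component of $x$ along $E$.
\medskip

The variational theory of the equation $H_Au+\mu u=|u|^{p-2}u$ goes back to Esteban and Lions \cite{EL}. We refer to \cite{AS} for the critical exponent, to \cite{DELL} for the associated interpolation inequalities, and to \cite{GHW,CCS} for equations of Choquard type. Bonheure, Nys and Van Schaftingen \cite{BNV} proved, in every dimension and for subcritical $p$, that ground states are symmetric when the field is weak, and they left open the case of an arbitrary field. For the three-dimensional Choquard equation, which describes the magnetopolaron, weak fields are treated in \cite{GWY}. A related asymptotic result for rotating condensates is in \cite{GLY}.

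The closest work to ours is that of Wu and Zhang \cite{WZ}, who recently obtained the axial symmetry of the three-dimensional magnetopolaron by a nonperturbative argument. They use a magnetic rearrangement inequality in the planes orthogonal to the field, of the type introduced by Erd\H{o}s \cite{Er}. This approach is suited to fields of rank two, and in particular to $n\le3$, where we claim no novelty for \eqref{CH}. When $n\ge4$, the field can act on two planes with different strengths. A rearrangement in the first plane then discards the phase, on which the energy in the second plane depends, and we know of no symmetry result for such fields outside a perturbative regime.

Our first result answers the question for the Choquard equation, with no restriction on the dimension or on the field.

\begin{theorem}\label{MAIN}
Let $n\ge2$, $0<\gamma<\min\{4,n\}$ and $\mu>-\lambda_0$. Then \eqref{CH} has ground states, and they are precisely the functions $e^{i\vartheta}\tau_\xi v$, where $\vartheta\in\R$, $\xi\in\R^n$ and $v$ is an $A$-symmetric ground state of
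\[
-\Delta v+|A|^2v+\mu v=\big(|x|^{-\gamma}*|v|^2\big)v\quad\text{in }\R^n .
\]
\end{theorem}

In particular, ground states have no vortices, and they feel the field only through the harmonic potential $|A|^2$. Our second result deals with the local interaction.

\begin{theorem}\label{MAIN2}
Assume that the field has full rank, that is $n=2m$, and that
\begin{itemize}
\item[{\rm(1)}] either $n=4$, $s=1$ and $-\lambda_0<\mu<0$,
\item[{\rm(2)}] or $s>n/4$ and $\mu>-\lambda_0$.
\end{itemize}
Then \eqref{CU} has ground states, and they are precisely the functions $e^{i\vartheta}\tau_\xi v$, where $\vartheta\in\R$, $\xi\in\R^n$ and $v$ is an $A$-symmetric ground state of
\[
(-\Delta+|A|^2+\mu)^sv=|v|^2v\quad\text{in }\R^n .
\]
\end{theorem}

Case (1) is the energy critical Schr\"odinger equation, in the first dimension which allows two independent field strengths. Case (2) includes nonlocal operators and operators of arbitrarily high order.

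We stress that our method needs a polynomial nonlinearity. It does not settle the question of \cite{BNV} for the subcritical powers $|u|^{p-2}u$ in dimension $n\ge4$.
\medskip

The proofs have two parts. First we show that the least action does not change if the term $-2\sum_j\omega_jL_j$ is removed from $H_A$. To do so, we express the optimal constant as the growth rate of the moments of a Gaussian field. These moments are sums, over cubic graphs, of inverse determinants, and the angular momentum enters a determinant only through the cycles of the graph. Then we apply this comparison to suitable perturbations of the problem, in order to show that every ground state is real after a magnetic translation and a change of phase.

Several ingredients are familiar in other contexts. Maxima of polynomials are estimated by high moments in \cite{Ba}, and operator norms are related to partition functions of random regular graphs in \cite{GSV}. Short cycles of random regular graphs are counted in \cite{Bo}, and determinants on large graphs are computed from local walks in \cite{Ly}.
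\medskip

The plan of the paper is the following. Section~\ref{sec:tools} contains the variational setting and the study of the problem without angular momentum. The comparison of the energies is proved in Section~\ref{sec:comp}. In Section~\ref{sec:rig} we deduce Theorems~\ref{MAIN} and~\ref{MAIN2}, and Section~\ref{sec:fin} collects some consequences.

\section{Magnetic models and mathematical tools}\label{sec:tools}

\subsection{Rotating oscillators}

We write $\|\cdot\|$ for the norm of $L^2(\R^n)$ and $\|\cdot\|_r$ for that of $L^r(\R^n)$. It is convenient to embed $H_A$ in the family
\begin{equation}\label{H}
H=-\Delta+\sum_j\omega_j^2|z_j|^2+\nu^2|y|^2-2\sum_j\Omega_jL_j,\qquad 0\le\Omega_j\le\omega_j,\quad \nu\ge0 .
\end{equation}
These operators are essentially self-adjoint on $C_c^\infty(\R^n)$. Throughout the paper, the superscript $\circ$ means that all the $\Omega_j$ are replaced by zero. For instance, $H_A^\circ=-\Delta+|A|^2$.

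The part of $H$ acting in the $j$-th plane has eigenvalues
\begin{equation}\label{spec}
2\omega_j+2(\omega_j-\Omega_j)l+2(\omega_j+\Omega_j)l',\qquad l,l'=0,1,2,\dots
\end{equation}
By Mehler's formula, its heat kernel is (we drop the index $j$)
\begin{equation}\label{mehler}
\frac{\theta_t}{\pi}\exp\Big(-\theta_t\big[\cosh(2\omega t)\,(|z|^2+|w|^2)-e^{2\Omega t}z\bar w-e^{-2\Omega t}\bar zw\big]\Big),
\end{equation}
where $\theta_t:=\omega/(2\sinh (2\omega t))$. The kernel $p_t(x,x')$ of $e^{-tH}$ is the product of these $m$ kernels and of a positive kernel in the variables $y,y'$, which does not depend on the $\Omega_j$. In particular $H\ge\lambda_0$ and $p_t^\circ>0$.

\subsection{The variational problem}\label{sec:var}

Let $s>0$ and $\mu>-\lambda_0$. We set
\[
\q(u):=\|(H+\mu)^{s/2}u\|^2,\qquad D_W(u):=\iint W(x-x')\,|u(x)|^2|u(x')|^2\,dx\,dx' .
\]
The kernel $W$ is called admissible if either $W=\int_0^\infty e^{-a|x|^2}\,d\mathfrak n(a)$ for a nonnegative Radon measure $\mathfrak n$ on $(0,\infty)$, or $W$ is the Dirac mass, in which case $D_W(u)=\|u\|_4^4$. Riesz kernels are admissible, because
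\begin{equation}\label{riesz}
|x|^{-\gamma}=\frac1{\Gamma(\gamma/2)}\int_0^\infty e^{-a|x|^2}a^{\gamma/2-1}\,da .
\end{equation}
We approximate the Dirac mass by $W_a(x):=(a/\pi)^{n/2}e^{-a|x|^2}$. For $u\in L^2$ one has
\begin{equation}\label{dirac}
D_{W_a}(u)\le\|u\|_4^4\qquad\text{and}\qquad\lim_{a\to\infty}D_{W_a}(u)=\|u\|_4^4 .
\end{equation}
We also write
\[
K:=(H+\mu)^{-s/2}=\int_0^\infty\kappa(t)\,e^{-tH}\,dt,\qquad\kappa(t):=\frac{t^{s/2-1}e^{-\mu t}}{\Gamma(s/2)},
\]
and we denote by $K_R$ the same integral restricted to $[1/R,R]$. The main quantity of the paper is
\begin{equation}\label{Lambda}
\Lambda:=\sup_{u\ne0}\frac{D_W(u)}{\q(u)^2}=\sup_{\|g\|=1}D_W(Kg).
\end{equation}

Equation \eqref{CH} corresponds to $H=H_A$, $s=1$ and $W=|x|^{-\gamma}$, and equation \eqref{CU} to $H=H_A$ and the Dirac mass. The action is $\frac12\q-\frac14D_W$. A nontrivial solution satisfies $\q(u)=D_W(u)$, so its action equals $\q(u)^2/(4D_W(u))$. Hence, when $\Lambda$ is attained, the least action is $1/(4\Lambda)$ and the ground states are the suitably normalized maximizers in \eqref{Lambda}.

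\subsection{Maximizers in the absence of rotation}

In this subsection $H^\circ=-\Delta+|A|^2$. The arguments are classical.

\begin{lemma}\label{osc1}
In the setting of Theorem~\ref{MAIN}, $\Lambda^\circ$ is finite and attained. Every maximizer is $A$-symmetric, up to a constant phase and a translation in $y$.
\end{lemma}

\begin{proof}
The form $\q^\circ(v)$ controls $\|v\|_{H^1}^2+\||z|v\|^2$. By the Hardy--Littlewood--Sobolev inequality, $D_W$ is continuous on $L^r$, with $r:=4n/(2n-\gamma)$. This exponent is larger than $2$ and Sobolev subcritical, so $\Lambda^\circ<\infty$.

The quotient does not decrease if $v$ is replaced by $|v|$. Nor does it decrease under Schwarz symmetrization along an eigenspace of $|A|^2$, by the P\'olya--Szeg\H{o} and Riesz inequalities (see \cite{BS} and \cite[Chapter 3]{LL}). So there is a maximizing sequence $v_i\ge0$, with $\q^\circ(v_i)=1$, which is radially nonincreasing in $y$. We have $\||z|v_i\|\le C$ and, if $k\ge1$, $\int v_i^2\,dz\le C|y|^{-k}$. Thus the $L^2$ norm of $v_i$ on a unit cube $Q$ tends to zero as $Q$ goes to infinity, uniformly in $i$, and by interpolation so does the $L^r$ norm. Summing the inequalities $\|v_i\|_{L^r(Q)}^r\le C\|v_i\|_{L^r(Q)}^{r-2}\|v_i\|_{H^1(Q)}^2$, we see that $v_i$ is precompact in $L^r$. Hence $\Lambda^\circ$ is attained.

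Let $v$ be a maximizer. Then $|v|$ is one too, so it is locally bounded away from zero, by its equation and the strong maximum principle. Since $|\nabla|v||=|\nabla v|$, the phase of $v$ is constant, and we may suppose $v>0$. Symmetrization along an eigenspace contained in $\C^m$ strictly decreases $\int|A|^2v^2$, unless it leaves $v$ unchanged. Finally, symmetrization in $y$ must give equality in the Riesz inequality for almost every pair of slices $v^2(z,\cdot)$, $v^2(z',\cdot)$. The kernel is strictly decreasing, so by \cite[Theorem 3.9]{LL} the slices are radially nonincreasing about a common center.
\end{proof}

\begin{lemma}\label{osc2}
In the setting of Theorem~\ref{MAIN2}, $\Lambda^\circ$ is finite, and every sequence with $\|h_i\|=1$ and $\|K^\circ h_i\|_4^4\to\Lambda^\circ$ is precompact in $L^2$. Every maximizer $v=K^\circ h$ is $A$-symmetric, up to a constant phase.
\end{lemma}

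\begin{proof}
Here $H^\circ$ has compact resolvent. We may suppose that $h_i\rightharpoonup h$, and we have to show that $\|h\|=1$. In case (2), the bound $\|e^{-tH^\circ}\|_{L^2\to L^4}\le C\min\{t,1\}^{-n/8}e^{-\lambda_0t}$ shows that $(H^\circ+\mu)^{-s'/2}$ maps $L^2$ to $L^4$ for $n/4<s'<s$. So $K^\circ:L^2\to L^4$ is compact, and the claim follows.

In case (1), let $S$ be the best constant in $S\|v\|_4^2\le\|\nabla v\|^2$. By \cite[Lemma 1.1]{BN}, on any ball of $\R^4$ and for any $\lambda>0$ there is $v\in H^1_0$ with $\|\nabla v\|^2-\lambda\|v\|^2<S\|v\|_4^2$. Since $|A|^2+\mu\le\mu/2<0$ near the origin, we get $S^{-2}<\Lambda^\circ<\infty$. Moreover $K^\circ(h_i-h)\to0$ in $L^2$, so the Brezis--Lieb lemma \cite[Theorem 1.9]{LL} gives
\[
\Lambda^\circ\le\Lambda^\circ\|h\|^4+S^{-2}(1-\|h\|^2)^2 .
\]
This forces $\|h\|=1$.

Now let $v=K^\circ h$ be a maximizer. Since $p^\circ_t>0$, the phase of $h$ is constant, and we may suppose $h\ge0$ and $v>0$. With $f:=v^3$, the pair $(f,h)$ maximizes $\langle f,K^\circ h\rangle$ among pairs with the same norms in $L^{4/3}\times L^2$. By \eqref{mehler},
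\[
p^\circ_t(x,x')=G(x)\,F(x-x')\,G(x'),
\]
where $F$ and $G$ are $A$-symmetric Gaussians depending on $t$.

Let $\Sigma:=\{x\cdot e<c\}$, where $c>0$ and $e$ lies in an eigenspace of $|A|^2$, and let $x^\dagger$ be the reflection of $x$ across $\partial\Sigma$. Put $\tilde f:=Gf$ and $\tilde h:=Gh$. Then $\langle f,e^{-tH^\circ}h\rangle$ is the integral over $\Sigma\times\Sigma$ of
\begin{align*}
&F(x^\dagger-x')\,\big(\tilde f(x)+\tilde f(x^\dagger)\big)\big(\tilde h(x')+\tilde h(x'^\dagger)\big)\\
&\qquad+\big(F(x-x')-F(x^\dagger-x')\big)\big(\tilde f(x)\tilde h(x')+\tilde f(x^\dagger)\tilde h(x'^\dagger)\big).
\end{align*}
Here $F(x-x')\ge F(x^\dagger-x')$ and $G(x)>G(x^\dagger)$. Thus neither term decreases if we polarize $f$ and $h$, that is, if we place in $\Sigma$ the larger of the two values at reflected points. The integral of the first term increases strictly, unless $f(x)\ge f(x^\dagger)$ a.e.\ in $\Sigma$. So this inequality holds for every such $\Sigma$, which means that $v$ is $A$-symmetric (see \cite{BS}).
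\end{proof}

The operators $H_A$ and $H_A^\circ$ coincide on the invariant subspace of functions which are radial in each $z_j$. Therefore, in the setting of either theorem,
\begin{equation}\label{easy}
\q(v)=\q^\circ(v)\ \text{ for $A$-symmetric $v$},\qquad\text{and}\qquad\Lambda\ge\Lambda^\circ .
\end{equation}

\section{Comparison of the energies}\label{sec:comp}

In this section we prove the inequality $\Lambda\le\Lambda^\circ$, for any operator of the form \eqref{H}. We will need some freedom in the choice of the interaction, and so we introduce the following class.

\begin{definition}{\rm
Let $\m$ be a finite real measure with compact support in $(0,\infty)^4\times[0,\infty)$, invariant under $(t_1,t_2,t_3,t_4,a)\mapsto(t_3,t_4,t_1,t_2,a)$. Writing $g_t:=e^{-tH}g$, the Gaussian form with measure $\m$ is
\begin{equation}\label{T}
T(g):=\int\!\!\iint e^{-a|x-x'|^2}\,\overline{g_{t_1}(x)}\;\overline{g_{t_2}(x')}\;g_{t_3}(x)\,g_{t_4}(x')\,dx\,dx'\,d\m .
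\end{equation}
It is real valued, and we set $\|T\|:=\sup_{\|g\|=1}|T(g)|$.
}\end{definition}

Let $\PP$ be the set of nonnegative functions $h$ with $\|h\|=1$. If $\m\ge0$, the positivity of $p_t^\circ$ gives $\|T^\circ\|=\sup_{h\in\PP}T^\circ(h)$.

\begin{proposition}\label{KEY}
If $\m\ge0$, then $\|T\|\le\|T^\circ\|$.
\end{proposition}

In the proof we may assume that
\begin{equation}\label{strict}
\Omega_j<\omega_j\ \text{ for every }j,\qquad\text{and}\qquad\nu>0 .
\end{equation}
Indeed, $H+\eps|x|^2$ is of the form \eqref{H} and satisfies \eqref{strict}. Its semigroup converges strongly to that of $H$ as $\eps\to0$, while the heat kernel of $H^\circ+\eps|x|^2$ lies between $0$ and $p^\circ_t$.

Under \eqref{strict}, the operator $e^{-tH}$ is of trace class, by \eqref{spec}. Moreover, for $t$ in a compact subset of $(0,\infty)$,
\begin{equation}\label{gauss}
|p_t(x,x')|\le Ce^{-c(|x|^2+|x'|^2)} .
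\end{equation}

\subsection{Moment arguments}

Let $t_0>0$ be smaller than all the times in the support of $\m$. Then $T(g)=\widetilde T(e^{-t_0H}g)$, where $\widetilde T$ is a bounded quartic form on $L^2$. Take an orthonormal basis $(e_i)$ of $L^2$ and independent standard complex Gaussian variables $\zeta_i$, with $\E|\zeta_i|^2=1$. Then
\[
\phi:=\sum_i\zeta_i\,e^{-t_0H}e_i
\]
is a Gaussian vector in $L^2$, whose law does not depend on the basis. For even $N$ we define
\[
\mathcal M_N:=\frac{\E\big[\widetilde T(\phi)^N\big]}{(2N)!} .
\]

\begin{lemma}\label{mom}
We have $\mathcal M_N^{1/N}\to\|T\|$ as $N\to\infty$ along the even integers.
\end{lemma}

\begin{proof}
Let $[\,\cdot\,]_N$ be the $L^N$ norm on the probability space, and let $\alpha_N:=((2N)!)^{1/N}=[\,|\zeta_1|^4]_N$. We have to show that $[\widetilde T(\phi)]_N/\alpha_N\to\|T\|$.

Given $g$ with $\|g\|=1$, choose a basis with $e_1=g$. Then
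\[
\E\big[\widetilde T(\phi)\,\big|\,\zeta_1\big]=T(g)|\zeta_1|^4+O(1+|\zeta_1|^3).
\]
By Jensen's inequality, $[\widetilde T(\phi)]_N\ge|T(g)|\alpha_N-C\alpha_N^{3/4}$, which gives the lower bound.

For the upper bound, choose an eigenbasis, with $e^{-t_0H}e_i=c_ie_i$ and $0<c_i\le1$. Fix $d$ and let $Y:=\sum_{i\le d}|\zeta_i|^2$ and $Y':=\sum_{i>d}c_i^2|\zeta_i|^2$. Splitting $\phi$ accordingly and using Young's inequality, we find, for any $\eps>0$,
\[
|\widetilde T(\phi)|\le(\|T\|+\eps)\,Y^2+C_\eps\,(Y')^2,
\]
with $C_\eps$ independent of $d$. Since $\E Y^{2N}=(2N+d-1)!/(d-1)!$, we have $[Y^2]_N/\alpha_N\to1$. By the triangle inequality, $[(Y')^2]_N\le(\sum_{i>d}c_i^2)^2\alpha_N$. We conclude by letting $N\to\infty$, then $d\to\infty$, and then $\eps\to0$.
\end{proof}

We now expand $\mathcal M_N$. The fields $\phi_t:=e^{-(t-t_0)H}\phi$ satisfy
\[
\E\big[\phi_t(x)\overline{\phi_{t'}(x')}\big]=p_{t+t'}(x,x'),\qquad\E\big[\phi_t(x)\phi_{t'}(x')\big]=0 .
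\]
We call $x_{2i-1}$ and $x_{2i}$ the space variables of the $i$-th copy of \eqref{T}, and $a_i$ its parameter $a$. Each point $x_v$ carries a factor $\overline{\phi_{t'_v}(x_v)}\phi_{t_v}(x_v)$. Wick's formula then gives
\begin{equation}\label{wick}
\mathcal M_N=\int\frac1{(2N)!}\sum_{\sigma}Z_\sigma\;d\m^{\otimes N},
\end{equation}
where $\sigma$ runs over the permutations of $\{1,\dots,2N\}$ and
\[
Z_\sigma:=\int\prod_{i=1}^Ne^{-a_i|x_{2i-1}-x_{2i}|^2}\prod_{v=1}^{2N}p_{t_v+t'_{\sigma(v)}}(x_v,x_{\sigma(v)})\,dx_1\dots dx_{2N}.
\]
Estimate \eqref{gauss} justifies the use of Fubini's theorem, and it also shows that $|Z_\sigma|\le C^N$.

\subsection{Graph arguments}

To a permutation $\sigma$ we associate a multigraph on $\{1,\dots,2N\}$. Its edges are the $N$ pairs $\{2i-1,2i\}$ and the $2N$ arcs $v\to\sigma(v)$, so that each vertex has degree three. Walks and cycles may run through an arc in either direction, and loops and double edges count as cycles.

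Fix an integer $\ell\ge1$. A cycle is short if its length is at most $\ell$. A vertex is bad if it lies within distance $\ell$ of a short cycle, and $b(\sigma)$ denotes the number of bad vertices.

\begin{lemma}\label{det}
There exists $\varrho\in(0,1)$, depending only on $H$ and on the support of $\m$, such that
\[
0<Z_\sigma\le Z_\sigma^\circ\,\exp\Big(m\,2^{\ell+1}b(\sigma)+\frac{2mN\varrho^\ell}{1-\varrho}\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{mehler}, $Z_\sigma$ is a positive factor independent of the $\Omega_j$, times one integral
\begin{equation}\label{plane}
\int_{\C^{2N}}\exp\Big(-\sum_{v,w}\bar z_v(\mathsf D-\mathsf B)_{vw}z_w\Big)dz
\end{equation}
for each of the $m$ planes. The matrix $\mathsf D$ is diagonal, and $\mathsf D$ and $\mathsf B$ are built as follows.
\begin{itemize}
\item A pair $\{v,w\}$ with parameter $a$ adds $a$ to $\mathsf D_{vv}$, $\mathsf D_{ww}$, $\mathsf B_{vw}$ and $\mathsf B_{wv}$.
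\item An arc $v\to w$ with time $t=t_v+t'_w$ adds $\theta_t\cosh(2\omega t)$ to $\mathsf D_{vv}$ and to $\mathsf D_{ww}$. It adds $\theta_te^{-2\Omega t}$ to $\mathsf B_{vw}$ and $\theta_te^{2\Omega t}$ to $\mathsf B_{wv}$.
\end{itemize}
In particular $\mathsf D=\mathsf D^\circ$. Since $\Omega<\omega$ and the parameters range in a compact set, there is $\varrho<1$ such that
\[
\sum_w\frac{\mathsf B_{vw}+\mathsf B_{wv}}2\le\varrho\,\mathsf D_{vv}\qquad\text{for every }v .
\]
So $\mathsf G:=\mathsf D^{-1/2}\mathsf B\mathsf D^{-1/2}$ has nonnegative entries, and its symmetric part has norm at most $\varrho$. This has three consequences. First, the Hermitian part of $\mathsf D-\mathsf B$ is positive definite, so \eqref{plane} equals $\pi^{2N}/\det(\mathsf D-\mathsf B)$. Second, $\|\mathsf G\|\le\|\mathsf G+\mathsf G^T\|\le2$. Third, $|\langle z,\mathsf Gz\rangle|\le\sum\mathsf G_{vw}|z_v||z_w|\le\varrho|z|^2$, so all the eigenvalues of $\mathsf G$ have modulus at most $\varrho$. Therefore \eqref{plane} equals
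\[
\frac{\pi^{2N}}{\det\mathsf D}\exp\Big(\sum_{r\ge1}\frac{\tr\mathsf G^r}r\Big),\qquad\text{with }\ 0\le\tr\mathsf G^r\le2N\varrho^r .
\]
The same holds for $\mathsf G^\circ$.

Now $(\mathsf G^r)_{vv}$ is a sum over the closed walks of length $r$ which start at $v$. The weight of a walk is its weight for $\Omega=0$, multiplied by $e^{-2\Omega t}$ for each forward step along an arc of time $t$, and by $e^{2\Omega t}$ for each backward step. If $r\le\ell$ and $v$ is not bad, the edges used by the walk form a tree. Then each edge is crossed equally often in the two directions, and these factors cancel. Hence $(\mathsf G^r)_{vv}=((\mathsf G^\circ)^r)_{vv}$. At the bad vertices we use $(\mathsf G^r)_{vv}\le2^r$, and we obtain
\[
\sum_{r\ge1}\frac{\tr\mathsf G^r-\tr(\mathsf G^\circ)^r}r\le b(\sigma)\sum_{r\le\ell}2^r+2N\sum_{r>\ell}\varrho^r .
\]
Taking the product over the planes completes the proof.
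\end{proof}

\begin{lemma}\label{cyc}
Fix $\ell$ and $\eps>0$, and let $P_N$ be the proportion of permutations with $b(\sigma)>\eps N$. Then $P_N^{1/N}\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Take a maximal family of vertex disjoint short cycles. Every bad vertex lies within distance $2\ell$ of a cycle of the family. So, if $b(\sigma)>\eps N$, the family has at least $q:=\lceil\eps N/(\ell\,3^{2\ell+1})\rceil$ members.

A cycle contains a number $r\ge1$ of arcs, and between two consecutive arcs it stays within one pair. Its set of arcs is thus determined by a sequence of $r$ pairs and, for each arc, by a direction and by an endpoint in each of two pairs. This gives at most $(8N)^r$ possible sets. On the other hand, a uniform random permutation contains a prescribed set of $f$ arcs with probability at most $(2N-f)!/(2N)!\le(e/(2N))^f$. A union bound over unordered families of $q$ disjoint cycles gives
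\[
P_N\le\frac1{q!}\Big(\sum_{r=1}^\ell(8N)^r\Big(\frac e{2N}\Big)^r\Big)^q=\frac{C_\ell^{\,q}}{q!} .
\]
Since $q$ grows linearly in $N$, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{KEY}]
In \eqref{wick} we use Lemma~\ref{det} if $b(\sigma)\le\eps N$, and $Z_\sigma\le C^N$ otherwise. Since $\m\ge0$ and $Z_\sigma^\circ>0$, we get
\[
\mathcal M_N\le e^{\eta N}\mathcal M_N^\circ+C^NP_N,\qquad\eta:=m\,2^{\ell+1}\eps+\frac{2m\varrho^\ell}{1-\varrho} .
\]
By Lemmas~\ref{mom} and~\ref{cyc}, $\|T\|\le e^\eta\|T^\circ\|$. Now let $\eps\to0$ and then $\ell\to\infty$.
\end{proof}

\begin{corollary}\label{COMP}
For every operator \eqref{H}, every $s>0$, every $\mu>-\lambda_0$ and every admissible $W$, we have $\Lambda\le\Lambda^\circ$.
\end{corollary}

\begin{proof}
If $W$ is a mixture of Gaussians, let $W'$ be obtained by restricting $\mathfrak n$ to a compact interval. If $W$ is the Dirac mass, let $W':=W_a$. Then $g\mapsto D_{W'}(K_Rg)$ is a Gaussian form with nonnegative measure. So, for $\|g\|=1$,
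\[
D_{W'}(K_Rg)\le\sup_{h\in\PP}D_{W'}(K_R^\circ h)\le\sup_{h\in\PP}D_W(K^\circ h)\le\Lambda^\circ .
\]
We let $R\to\infty$, using that $W'$ is bounded. Then we let $W'$ tend to $W$, using monotone convergence or \eqref{dirac}.
\end{proof}

\section{A rigidity phenomenon}\label{sec:rig}

From now on $H=H_A$. By \eqref{easy} and Corollary~\ref{COMP} we have $\Lambda=\Lambda^\circ$, and the $A$-symmetric maximizers for $H^\circ$ are maximizers for $H$. Thus all the functions listed in Theorems~\ref{MAIN} and~\ref{MAIN2} are ground states, and it remains to show that there are no others.

The measures which represent our problems have strictly positive densities. Hence they can be slightly perturbed with either sign, and the results of Section~\ref{sec:comp} still apply.

\subsection{The Choquard equation}

The idea is to tighten the oscillator, which allows a slightly faster rotation, and to offset the additional confinement by weakening the attraction. A maximizer with positive angular momentum would profit from this change, in contradiction with Corollary~\ref{COMP}.

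We set $M(v):=\|v\|^2$, $X(v):=\||x|v\|^2$ and $\overline M:=1/(\lambda_0+\mu)$. Let $u$ be a maximizer, normalized by $\q(u)=1$, and let $M_0:=M(u)$.

\begin{lemma}
We have $X(u)<\infty$ and $\nabla u\in L^2$.
\end{lemma}

\begin{proof}
We have $(H+\mu)u=\Phi u$, where $\Phi:=\Lambda^{-1}W*|u|^2\in L^{2n/\gamma}$. By the H\"older, diamagnetic and Sobolev inequalities, there is $R$ such that $\int_{|x|>R}\Phi|v|^2\le\frac12\q(v)$ for every $v$. Let $\psi:=\min\{|x|,i\}$. Testing the equation against $\psi^2u$ gives
\[
\q(\psi u)=\int\Phi\psi^2|u|^2+\int|\nabla\psi|^2|u|^2\le\frac12\q(\psi u)+R^2+M_0 .
\]
Letting $i\to\infty$ we get $X(u)<\infty$. Then $Au\in L^2$, and so $\nabla u\in L^2$.
\end{proof}

After a magnetic translation, we may assume that $\int x|u|^2=0$. Notice that
\begin{equation}\label{var}
\frac12\iint|x-x'|^2|v(x)|^2|v(x')|^2\,dx\,dx'\le M(v)X(v),
\end{equation}
with equality for $v=u$.

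\begin{lemma}\label{pen}
For every $\eta>0$ there exist $\Theta>0$, $\beta\ge M_0$ and a bounded kernel $U$ with the following properties. The kernel $W+\eps U$ is admissible for all small $\eps>0$, and the functional
\[
P(v):=D_U(v)+2\Theta M_0M(v)-\Theta M_0^2-\beta X(v)
\]
satisfies $P(u)\ge-\eta$, and $P(v)\le\eta$ whenever $M(v)\le\overline M$ and $X(v)<\infty$.
\end{lemma}

\begin{proof}
Let $E_b(x):=\frac1b\int_b^{2b}e^{-a|x|^2}da$ and $\chi:=(1-E_b)/(3b)$. Then
\[
0\le\chi\le\min\Big\{\frac{|x|^2}2,\frac1{3b}\Big\},
\]
and $\chi\to|x|^2/2$ as $b\to0$. We fix $b$ so that $D_\chi(u)\ge M_0X(u)-\eta/2$. Next we fix $\Theta\ge1/(3b)$ so that $(\overline M/(3b))^2\le4\Theta\eta$, and finally $c>0$ so that $3\Theta c\overline MX(u)\le\eta/2$. We define $\beta:=M_0+3\Theta c\overline M$ and
\[
U:=-\frac{E_b}{3b}-\Big(\Theta-\frac1{3b}\Big)E_c=\chi-\Theta+\Big(\Theta-\frac1{3b}\Big)(1-E_c).
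\]
The first expression and \eqref{riesz} show that $W+\eps U$ is admissible for small $\eps$. The second one and \eqref{var} give
\[
0\le D_U-D_\chi+\Theta M^2\le3\Theta c\,MX .
\]
Hence $P(u)\ge D_\chi(u)-\beta X(u)\ge-\eta$. If $M\le\overline M$, put $Y:=\min\{X,\overline M/(3b)\}$. Then $D_\chi\le MY$, and so
\begin{align*}
P&\le D_\chi-M_0X-\Theta(M-M_0)^2\\
&\le(M-M_0)Y-\Theta(M-M_0)^2\le\frac{Y^2}{4\Theta}\le\eta.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MAIN}]
Fix an index $j$ and $\eta>0$, and take $\Theta$, $\beta$ and $U$ from Lemma~\ref{pen}. For small $\eps>0$, let $W^\eps:=W+2\Lambda\eps U$ and
\[
\q_\eps(v):=\q(v)+\eps\big(\beta X(v)-2\Theta M_0M(v)\big)-2\Big(\sqrt{\omega_j^2+\eps\beta}-\omega_j\Big)\langle v,L_jv\rangle .
\]
This is the form of an operator of type \eqref{H}, with $\mu$ replaced by $\mu-2\eps\Theta M_0$. Indeed, all the squared frequencies have been increased by $\eps\beta$, and $\Omega_j$ has been raised to the new $j$-th frequency. The corresponding form without rotation is $\q_\eps^\circ=\q^\circ+\eps(\beta X-2\Theta M_0M)$. By Corollary~\ref{COMP},
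\begin{equation}\label{pert}
\frac{D_{W^\eps}(u)}{\q_\eps(u)^2}\le\sup_{v\neq 0}\frac{D_{W^\eps}(v)}{\q_\eps^\circ(v)^2} .
\end{equation}

Let $v$ be in the domain of $\q^\circ_\eps$, with $\q^\circ(v)=1$. Then $D_W(v)\le\Lambda$, $M(v)\le\overline M$ and $\q_\eps^\circ(v)\ge1-2\eps\Theta M_0\overline M$. Since $P(v)\le\eta$,
\begin{align*}
\Lambda^{-1}D_{W^\eps}(v)&\le1+2\eps\big(\beta X(v)-2\Theta M_0M(v)\big)+2\eps(\Theta M_0^2+\eta)\\
&\le\q_\eps^\circ(v)^2+2\eps(\Theta M_0^2+\eta).
\end{align*}
So the right hand side of \eqref{pert} is at most $\Lambda\big[1+2\eps(\Theta M_0^2+\eta)\big]+O(\eps^2)$. The left hand side equals
\[
\Lambda\Big[1+2\eps\Big(\Theta M_0^2+P(u)+\frac\beta{\omega_j}\langle u,L_ju\rangle\Big)\Big]+O(\eps^2).
\]
Comparing the terms of order $\eps$, we find $\beta\langle u,L_ju\rangle\le2\eta\,\omega_j$. Since $\beta\ge M_0$ and $\eta$ is arbitrary, $\langle u,L_ju\rangle\le0$ for every $j$. Consequently
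\[
\q^\circ(u)=\q(u)+2\sum_j\omega_j\langle u,L_ju\rangle\le\q(u).
\]
Thus $u$ is a maximizer for $H^\circ$, and we conclude by Lemma~\ref{osc1}.
\end{proof}

\subsection{The cubic equation}

Now the kernel is a Dirac mass, so we perturb the times instead. Let $u=Kg$ be a maximizer, with $\|g\|=1$.

\begin{lemma}\label{times}
Let $\psi$ be a bounded function with compact support in $(0,\infty)^4$. For each $a>0$, let $I_a$ be a Gaussian form whose measure is at least $\psi(t)\,dt\otimes(a/\pi)^{n/2}\delta_a$. Then, for every sufficiently small $\eps>0$,
\[
\Lambda+\eps\liminf_{a\to\infty}I_a(g)\le\limsup_{a\to\infty}\,\sup_{h\in\PP}\Big(\|K^\circ h\|_4^4+\eps I_a^\circ(h)\Big).
\]
\end{lemma}

\begin{proof}
Let $\eps|\psi(t)|\le\kappa(t_1)\cdots\kappa(t_4)$. For large $R$, the Gaussian form $D_{W_a}(K_R\,\cdot)+\eps I_a$ has nonnegative measure. By Proposition~\ref{KEY} and \eqref{dirac},
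\[
D_{W_a}(K_Rg)+\eps I_a(g)\le\sup_{h\in\PP}\Big(\|K^\circ h\|_4^4+\eps I_a^\circ(h)\Big).
\]
We let $R\to\infty$ and then $a\to\infty$.
\end{proof}

Let $\varphi$ be the positive multiple of $\exp(-\frac12\sum_j\omega_j|z_j|^2)$ with $\|\varphi\|=1$. Since the field has full rank, $\lambda_0$ is an isolated eigenvalue of $H$ and of $H^\circ$, by \eqref{spec}. Let $\Pi$ and $\Pi^\circ$ be the corresponding projections. Then $\Pi^\circ h=\langle\varphi,h\rangle\varphi$, while the range of $\Pi$ is the lowest Landau level, which consists of the functions $f\varphi\in L^2$ with $f$ entire. We define
\[
J_\tau:=\int_\tau^{\tau+1}e^{-t(H-\lambda_0)}\,dt .
\]
By the spectral theorem, $(H+\mu)^{s/2}(J_\tau-\Pi)\to0$ in norm as $\tau\to\infty$. Since $K$ maps $L^2$ to $L^2\cap L^4$, and the same argument applies to $H^\circ$, we have
\begin{equation}\label{J}
J_\tau\to\Pi\quad\text{and}\quad J_\tau^\circ\to\Pi^\circ\quad\text{in the norm of operators from $L^2$ to $L^2\cap L^4$.}
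\end{equation}
We will also use that $D_{W_a}$ is Lipschitz on bounded subsets of $L^4$, uniformly in $a$.

\begin{lemma}\label{coh}
The function $\Pi g$ is a nonzero multiple of $\tau_\xi\varphi$, for some $\xi\in\R^n$.
\end{lemma}

\begin{proof}
By the compactness in Lemma~\ref{osc2}, there is $c>0$ such that every $h\in\PP$ satisfies
\[
\|K^\circ h\|_4^4\le\Lambda-c\qquad\text{or}\qquad\langle\varphi,h\rangle\ge c .
\]
In the second case, \eqref{J} gives $D_{W_a}(J_\tau^\circ h)\ge c':=\frac12c^4\|\varphi\|_4^4$ for large $\tau$ and $a$. We apply Lemma~\ref{times} to $I_a:=-D_{W_a}(J_\tau\,\cdot)$, with $\eps\le c/c'$, and we find $\|J_\tau g\|_4^4\ge c'$ for all large $\tau$. Hence $\Pi g\ne0$.

Next we take
\[
I_a:=D_{W_a}(\varphi)\,\|J_\tau\,\cdot\|^4-D_{W_a}(J_\tau\,\cdot).
\]
The first term is a Gaussian form with constant kernel and nonnegative measure, so Lemma~\ref{times} applies again. By \eqref{J}, $I_a^\circ(h)\to0$ as $\tau\to\infty$, uniformly in $a$ and in $h\in\PP$. We apply the lemma for fixed $\tau$, divide by $\eps$ and let $\tau\to\infty$. This yields
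\begin{equation}\label{wehrl}
\|\Pi g\|_4^4\ge\|\varphi\|_4^4\,\|\Pi g\|^4 .
\end{equation}

The opposite inequality holds on the lowest Landau level, and its equality cases are known \cite{Ca}. For this exponent the argument is short. Write $\Pi g=f\varphi$, and expand $f(z)f(w)$ in powers of $z-w$, with coefficients depending on $z+w$. The terms are orthogonal for the weight $\varphi(z)^2\varphi(w)^2$. The whole sum has squared norm $\|\Pi g\|^4$, and the first term $f(\frac{z+w}2)^2$ has squared norm $\|\Pi g\|_4^4/\|\varphi\|_4^4$. So \eqref{wehrl} forces $f(z)f(w)=f(\frac{z+w}2)^2$. Therefore $f$ is a multiple of $\exp(\sum_j\omega_j\bar\xi_jz_j)$ for some $\xi$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MAIN2}]
By Lemma~\ref{coh}, after a magnetic translation and a change of phase, $\Pi g$ is a positive multiple of $\varphi$. We show that this determines the phase of $g$.

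Let $w_1$ and $w_2$ be bounded real functions with compact support in $(0,\infty)$, and let $S_i:=\int w_i(t)e^{-tH}dt$. We set
\[
\iota(g):=\im\big(\overline{S_1g}\,S_2g\big)\in L^2,\qquad I_a(g):=\int\iota(g)\,\big(W_a*\iota(g)\big).
\]
Then $I_a$ is a Gaussian form as in Lemma~\ref{times}, with
\[
\psi(t)=-\tfrac14\,\varsigma(t_1,t_3)\,\varsigma(t_2,t_4),\qquad\varsigma(t,t'):=w_1(t)w_2(t')-w_2(t)w_1(t').
\]
Since $p_t^\circ$ is real, $I_a^\circ$ vanishes on $\PP$. So the lemma gives $\Lambda+\eps\|\iota(g)\|^2\le\Lambda$, that is $\iota(g)=0$.

We choose $S_1=J_\tau$ and let $\tau\to\infty$. Since $\Pi g>0$, the function $S_2g$ is real. As $w_2$ is arbitrary, $g_t=e^{-tH}g$ is real for every $t>0$, and so is $Hg_t=-\partial_tg_t$. Now $H=H^\circ+2iA\cdot\nabla$, so taking imaginary parts gives $A\cdot\nabla g_t=0$. Thus $H^\circ g_t=Hg_t\in L^2$ in the sense of distributions. By essential self-adjointness $g_t$ lies in the domain of $H^\circ$, and therefore $g_t=e^{-tH^\circ}g$.

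Consequently $u=Kg=K^\circ g$ is a maximizer for $H^\circ$, and we conclude by Lemma~\ref{osc2}.
\end{proof}

\section{Further comments on rotating traps and other powers}\label{sec:fin}

The identity $\Lambda=\Lambda^\circ$ also describes how the energy depends on the field. In the setting of Theorem~\ref{MAIN}, the quantity $\q^\circ(v)$ is strictly increasing in each $\omega_j$ for $v\ne0$, and $\Lambda^\circ$ is attained. So the least action is strictly increasing in each field strength separately. For power nonlinearities and weak fields, a monotonicity of this kind was obtained in \cite{BNV}.

Corollary~\ref{COMP} applies as well to a harmonic trap which rotates in several planes with subcritical speeds. In this case no translation is needed.

\begin{corollary}
Let $H$ be as in \eqref{H}, with $\Omega_j<\omega_j$ for every $j$. Let $s=1$, let $W$ be admissible and assume that $0<\Lambda^\circ<\infty$. Then $\Lambda=\Lambda^\circ$, and every maximizer for $H$ is a maximizer for $H^\circ$.
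\end{corollary}

\begin{proof}
The forms $\q$ and $\q^\circ$ agree on real functions, so $\Lambda\ge\Lambda^\circ$. Choose $\alpha\in(0,1)$ with $\Omega_j/\alpha<\omega_j$ for every $j$. Then $\q=(1-\alpha)\q^\circ+\alpha\q'$, where $\q'$ has rotation speeds $\Omega_j/\alpha$. By Corollary~\ref{COMP}, both $\q^\circ$ and $\q'$ are at least $(D_W/\Lambda^\circ)^{1/2}$. Hence $\Lambda=\Lambda^\circ$, and a maximizer for $H$ gives equality in both bounds.
\end{proof}

Finally, the polynomial structure of the interaction enters through Wick's formula \eqref{wick}, and we have no substitute for it when the interaction is $\int|u|^p$ with $2<p<4$. For these exponents, the symmetry of the ground states in a strong field of rank at least four is not decided by this paper.

\end{document}
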